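\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title{{\bf Compactness of the moduli space of unitary full conformal field theories}}
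\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kontsevich and Soibelman conjectured that unitary full conformal field
theories with central charge bounded above and spectral gap bounded below
form a compact space. We prove this compactness for theories given by
two-dimensional conformal nets with the split property, allowing the
spectrum to have a continuous part. Haag duality for two double cones, the
operator-algebraic form of modular invariance, passes to the limit. The
main estimate says that the heat kernel of such a theory can be
approximated in a noncommutative $L^{1}$-norm by an operator whose rank
depends only on the central charge, the gap, the time and the accuracy. For
strongly local unitary full field algebras, it gives a universal bound on
the number of fields with bounded weights and bounded four-point functions.
We assume neither rationality nor modular invariance, and the central
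charge may be arbitrarily large and the gap arbitrarily small.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper proves a compactness theorem for unitary full conformal field
theories, given as nets of local operator algebras, which have the
following properties: (i) The left and right central charges are at most
$c$. (ii) The vacuum $\Omega$ is unique and the rest of the spectrum of
$\dd=L^{L}(0)+L^{R}(0)$ lies in $[\delta,\infty)$, where $\delta>0$. (iii)
The split property holds, as it does whenever the torus partition function
is finite. We show that every sequence of such theories has a subsequence
converging to a theory with the same three properties (Theorem \ref{main}).
The reason is a uniform bound on the number of degrees of freedom. Let $a$
run over the unit ball of the algebra of a fixed bounded region. Then the
vectors $e^{-\dd}a\Omega$ are covered by a number of balls of radius $\eta$
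which depends on the region and on $c$, $\delta$ and $\eta$, but not on the
theory (Theorem \ref{rank} and Corollary \ref{cover}).

Huang and Kong \cite{HK} introduced full field algebras and constructed
them from rational vertex operator algebras. One of their motivations was
that geometric applications, mirror symmetry in particular, require both
chiralities. Such applications involve families of theories and their
limits. In \cite{KS}, Kontsevich and Soibelman based their picture of
mirror symmetry on the expectation that the theories satisfying (i) and
(ii) form a compact real analytic stack, so that theories of bounded central
charge can degenerate only if the gap closes. Their model was Gromov's
precompactness theorem, with $c$ as the dimension and $\delta^{-1/2}$ as the
diameter. They did not specify a topology. Precompactness in a natural
topology was restated as Conjecture 2 by Acharya and Douglas \cite{AD} and
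is presented as a conjecture in \cite{So}. The problem of giving the moduli
space a topology is also in Huang's list \cite{H}.

Roggenkamp and Wendland \cite{RW} defined limits of conformal field theories
and computed examples. Hellerman and Schmidt-Colinet \cite{HS} used modular
invariance to bound the number of states when the total central charge is
less than $48$ and there are no relevant operators. Ooguri and Wang
\cite{OW} studied families in which the gap closes. For chiral conformal
nets, Morinelli, Tanimoto and Weiner \cite{MTW} proved the split property,
and Henriques and Tener \cite{HT} proved the trace class condition. Chiral
weights are integers, so a gap is automatic there. An example in
\cite{MTW} shows that a finite central charge alone does not limit the size
of a full theory. We know of no earlier result that controls this size for
arbitrary $c$ and $\delta$.

Our theorem differs from the most optimistic reading of \cite{KS}, because
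we allow limits with continuous spectrum and do not bound the number of all
states below a given weight. Physical arguments indicate that such a bound
is false: at the singular points of the K3 moduli space, a continuum is
expected to form above a positive threshold \cite{SW} \cite{LSSWY}. We do
not use or prove this. We do show that in strongly local full field algebras
the number of states can diverge only if four-point functions diverge
(Corollary \ref{fields}). We prove nothing about an analytic structure on
the moduli space, and our constants are not effective.

The proof studies the vacuum as a state on the algebra generated by two
distant regions. First, since spins are integers, this state hardly changes
in norm when one of the regions is boosted. The idea of exploiting the
holomorphic dependence of such states comes from \cite{MTW}. Second, we
combine this with averaging over translations and with an analyticity
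argument going back to Borchers \cite{B1}. The conclusion is that the state
hardly depends on the position of the small region. Third, we show that the
square root of the state has energy bounded in terms of $c$. The idea of
lowering the energy by changing a purification is due to Wall \cite{W} and
to Ceyhan and Faulkner \cite{CF}. Together these facts force the square root
to be concentrated at energies near $0$, and then the gap makes the state
nearly a product. The outline resembles Salez's proof \cite{Sa} that
expanders of bounded degree cannot have nonnegative curvature.

Section 1 contains the definitions and their first consequences. Section 2
contains the estimates that depend only on the central charge. In Section 3
we bring in the gap, prove the compactness theorem and apply the estimates
to full field algebras.

\section{Definitions and first consequences}

Consider a Hilbert space $H$ with commuting nonnegative self-adjoint
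operators $L^{L}(0)$ and $L^{R}(0)$. Let $\dd$ be their sum and let
$H^{\infty}$ be the space of smooth vectors for $\dd$. Assume that these
operators belong to two commuting unitary representations $L^{L}(m)$,
$L^{R}(m)$, $m\in\Z$, of the Virasoro algebra on $H^{\infty}$, with central
charges $c^{L}$, $c^{R}$. Every statement about the left side has an analogue
on the right, which we use without comment.

For a real smooth vector field $f=\sum_{m}f_{m}e^{im\theta}\partial_{\theta}$,
put $T^{L}(f)=\sum_{m}f_{m}L^{L}(m)$. This operator is essentially
self-adjoint on $H^{\infty}$, and these operators integrate to a projective
unitary representation $U^{L}$ of the universal cover of the group of
orientation-preserving diffeomorphisms of the circle. For the norms
$\|\psi\|_{k}=\|(1+\dd)^{k}\psi\|$ we have
\begin{equation}\label{sobolev}
\|T^{L}(f)\psi\|_{k}\le C_{k}\|f\|_{C^{k+3}}\|\psi\|_{k+1},\qquad
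\|e^{iT^{L}(f)}\psi\|_{k}\le C_{k,f}\|\psi\|_{k},
\end{equation}
where the constants depend on the representation only through an upper bound
for $c^{L}$. See \cite{GW} and \cite{TL}; the proofs do not need a discrete
spectrum. On the M\"obius subgroup, $U^{L}$ is a true representation. We
write $U(\gamma)=U^{L}(\gamma^{L})U^{R}(\gamma^{R})$ for
$\gamma=(\gamma^{L},\gamma^{R})$.

We need two formulas from \cite{FH}. Let $x$ be a positively oriented M\"obius
coordinate identifying the circle minus a point with $\R$. If $\gamma$ is a
compactly supported diffeomorphism of $\R$ and $1/\gamma'=g^{2}$, then
\begin{equation}\label{schwarz}
U^{L}(\gamma)^{*}T^{L}(\partial_{x})U^{L}(\gamma)
=T^{L}(g^{2}\partial_{x})+\frac{c^{L}}{12\pi}\int g'(x)^{2}dx.
\end{equation}
For every real $g\in C_{c}^{\infty}(\R)$,
\begin{equation}\label{qei}
T^{L}(g^{2}\partial_{x})\ge-\frac{c^{L}}{12\pi}\int g'(x)^{2}dx.
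\end{equation}

The {\it cylinder} is the quotient of $\R^{2}$, with light-cone coordinates
$(\theta,\theta')$, by the translation $(2\pi,-2\pi)$. A {\it double cone} is
the image of a product $I\times J$ of open intervals of length less than
$2\pi$. The causal complement $O'$ of a double cone $O$ is again a double
cone. We write $O\Subset\tilde O$ if the closure of $O$ lies in $\tilde O$.

\begin{defn}\label{net}
{\rm A {\it conformal net} $\A$ consists of a Hilbert space $H$ as above, a
unit vector $\Omega$, and von Neumann algebras $\A(O)$ on $H$ indexed by the
double cones, such that:
\begin{enumerate}
\item $\A(O)\subset\A(\tilde O)$ if $O\subset\tilde O$, and $\A(O')$ commutes
with $\A(O)$.
\item $U(\gamma)\A(O)U(\gamma)^{*}=\A(\gamma O)$ and
$e^{2\pi i(L^{L}(0)-L^{R}(0))}=1$.
\item $e^{iT^{L}(f)}\in\A(I\times J)$ if $f$ is supported in the image of $I$
in the circle, and similarly on the right.
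\item $\ker\dd=\C\Omega$, and $\Omega$ is cyclic for the algebra generated by
all the $\A(O)$.
\end{enumerate}}
\end{defn}

We denote the vacuum state by $\omega$. The following facts are standard
\cite{BGL} \cite{KL}. The vector $\Omega$ is cyclic and separating for each
$\A(O)$ (the Reeh--Schlieder property). We have $\A(O)'=\A(O')$. The modular
group of $\A(O)$ is a one-parameter group of M\"obius transformations
depending only on $O$. The algebra $\A(O)$ is generated by the $\A(\tilde O)$
with $\tilde O\Subset O$ and is the intersection of those with
$O\Subset\tilde O$. Two diffeomorphisms agreeing near the closure of $O$ act
in the same way on $\A(O)$.

\begin{defn}
{\rm A conformal net is {\it split} if, whenever $O\Subset\tilde O$, the
functional $a\otimes b\mapsto\omega(ab)$ extends to a normal state on
$\A(O)\vt\A(\tilde O)'$. It is {\it complete} if
$$(\A(O_{1})\vee\A(O_{3}))'=\A(O_{2})\vee\A(O_{4})$$
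whenever $O_{1}\Subset O_{3}'$ and $O_{2}$, $O_{4}$ are the two components of
the causal complement of $O_{1}\cup O_{3}$. We denote by $\MM(c,\delta)$ the
class of split conformal nets with $c^{L},c^{R}\le c$ for which the spectrum
of $\dd$ lies in $\{0\}\cup[\delta,\infty)$.}
\end{defn}

We use the coordinates $u=\tan(\theta/2)$, $v=\tan(\theta'/2)$ and put
$$O_{s,t}=\{|u|<e^{-s},\ |v|<e^{-t}\},\qquad D=O_{0,0},\qquad M=\A(D).$$
Let $\Delta$ and $\JJ$ be the modular operator and conjugation of
$(M,\Omega)$. For $a\in M$ put $j(a)=\Delta^{1/4}a\Omega$ and
$\bar a=\JJ a\JJ\in M'$. Then $\|j(a)\|\le\|a\|$. For $s,t\ge0$, let
$\beta_{s,t}:M\to\A(O_{s,t})$ be the isomorphism given by the dilation
$(u,v)\mapsto(e^{-s}u,e^{-t}v)$. The operators
$$P_{\pm}^{L}=T^{L}\big(\tfrac14(1\mp u)^{2}\partial_{u}\big)$$
are nonnegative and have sum $L^{L}(0)$. For $r\ge0$,
$\Ad e^{\pm irP^{L}_{\pm}}$ maps $M$ into itself. The next lemma is well
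known; compare \cite{BDL}.

\begin{lemma}\label{quarter}
For $a,b\in M$ and $r,s,t\ge0$,
\begin{align}
j\big(\Ad e^{\pm irP^{L}_{\pm}}(a)\big)&=e^{-rP^{L}_{\pm}}j(a),\label{q1}\\
j(\beta_{s,t}(a))&=e^{-sL^{L}(0)-tL^{R}(0)}j(a),\label{q2}\\
\omega(\beta_{s,t}(a)\bar b)&=
\langle j(b),e^{-sL^{L}(0)-tL^{R}(0)}j(a)\rangle.\label{q3}
\end{align}
\end{lemma}
\pf
By Borchers' theorem \cite{B2},
$\Delta^{iy}P^{L}_{\pm}\Delta^{-iy}=e^{\mp2\pi y}P^{L}_{\pm}$. Analytic
continuation to $y=-i/4$ gives (\ref{q1}). Since
$-u=\frac14(1-u)^{2}-\frac14(1+u)^{2}$, the Trotter formula and the closedness
of $\Delta^{1/4}$ give (\ref{q2}). Finally,
$\bar b^{*}\Omega=\Delta^{1/2}b\Omega$, which gives (\ref{q3}).
\epfv

\begin{prop}
If $\Tr e^{-s\dd}<\infty$ for all $s>0$, then $\A$ is split.
\end{prop}
\pf
By M\"obius covariance we may assume $\tilde O=D$ and $O\subset O_{s,s}$ with
$s>0$. Expanding (\ref{q3}) in an eigenbasis of $\dd$ expresses the functional
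as a norm-convergent sum of products of normal functionals.
\epfv

\begin{rema}
{\rm Simple unitary strongly rational vertex operator algebras give
completely rational chiral nets with the same representation theory; see
\cite{CKLW} for the construction and \cite{O} for the general statement. The
space $\bigoplus_{a}W^{a}\otimes W^{a'}$ of \cite{HK} is then dense in the
vacuum space of the associated Longo--Rehren net \cite{LR}, which is split and
complete \cite{KLM}. For irrational lattice models see \cite{AGT}. These
results supply examples and are not used in the proofs.}
\end{rema}

From now on all nets are split. For $O\Subset D$, put
$$\B(O)=\A(O)\vt M'.$$
Multiplication extends to a normal representation $\pi$ of $\B(O)$ on $H$,
namely the GNS representation of the normal state
$$\varphi=\omega\circ\pi.$$
If $g$ is a M\"obius transformation with $gO\Subset D$, let
$\alpha_{g}=\Ad U(g)\otimes\id:\B(O)\to\B(gO)$. This isomorphism moves $O$ and
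keeps $D'$ fixed. If $\gamma^{L}$ and $\gamma^{R}$ are compactly supported in
$(-1,1)$ and $\gamma$ agrees with $g$ near the closure of $O$, then
$U(\gamma)\in M$, and hence
\begin{equation}\label{inner}
\pi(\alpha_{g}X)=U(\gamma)\pi(X)U(\gamma)^{*}\qquad\mbox{for }X\in\B(O).
\end{equation}
Suppose that $\gamma$ is joined to the identity by a smooth path with velocity
fields $f_{r}^{L}$, $f_{r}^{R}$, $0\le r\le1$. Differentiation along the path
gives
\begin{equation}\label{lip}
\|\varphi\circ\alpha_{g}-\varphi\|_{\B(O)}\le
2\int_{0}^{1}\big(\|T^{L}(f_{r}^{L})\Omega\|+\|T^{R}(f_{r}^{R})\Omega\|\big)dr.
\end{equation}
Here $\|T^{L}(f)\Omega\|$ is $\sqrt{c^{L}}$ times a M\"obius-invariant seminorm
of $f$ that does not depend on the net. We write $\tau_{a}$ for $\alpha_{g}$
when $g(u,v)=(u+a,v)$, and $\Lambda_{w}$ for $\alpha_{g}$ when
$g(u,v)=(e^{-w}u,e^{w}v)$.

We fix a free ultrafilter $\U$ on the positive integers and write $\lim_{\U}$
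for limits along it.

\section{Central charges and correlations between distant regions}

In this section $c$ is a fixed positive integer and every net has
$c^{L}=c^{R}=c$. Constants denoted by $C$ depend only on $c$. The subspace of
$H$ generated from $\Omega$ by the two Virasoro algebras is
$H_{c}\otimes H_{c}$, where $H_{c}$ is the completed vacuum module of central
charge $c$. In particular, it does not depend on the net.

Choose $s_{0}>5$ and an even real function $\chi\in C_{c}^{\infty}(-1,1)$ which
equals $1$ near $[-e^{-s_{0}},e^{-s_{0}}]$ and satisfies $|u\chi'(u)|\le1/5$.
For complex $w$ with $|w|<4$, put
$$\gamma_{w}(u)=ue^{-w\chi(u)}.$$
This map is odd, its derivative never vanishes, and its modulus is a strictly
increasing function of $|u|$. So it embeds $\R\cup\{\infty\}$ smoothly in the
Riemann sphere, avoiding $\pm2i$. For real $w$ it is a diffeomorphism
supported in $(-1,1)$.

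\begin{lemma}\label{hol}
There is a holomorphic map $\Xi$ from the disc $|w|<4$ to $H_{c}$ such that
$\langle\Xi(\bar w),\Xi(w)\rangle$ never vanishes and $\Xi(w)$ is proportional
to $U^{L}(\gamma_{w})^{*}\Omega$ for real $w$.
\end{lemma}
\pf
We use the description of the free boson in \cite{Se}. The space of functions
of class $H^{1/2}$ on the circle, modulo constants, is
$W_{0}\oplus\overline{W}_{0}$. Here $W_{0}$ gives the annihilation operators
and consists of boundary values of functions holomorphic on one side of the
circle. The pullback of $W_{0}$ by a diffeomorphism $\gamma$ is the graph of a
symmetric Hilbert--Schmidt operator $Z$ with $\|Z\|<1$. The Gaussian vector
$e_{Z}$ annihilated by this graph is proportional to
$U^{L}(\gamma)^{*}\Omega$. It depends holomorphically on $Z$, and
$\langle e_{Z'},e_{Z}\rangle=\det(1-Z'^{*}Z)^{-1/2}\ne0$.

Let $W_{w}$ consist of the functions $h\circ\gamma_{w}$, where $h$ is
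holomorphic on the corresponding side of the curve $\gamma_{w}$. By the Riemann
mapping theorem for smooth curves, $W_{w}$ is the pullback of $W_{0}$ by a
diffeomorphism. So it is the graph of an operator $Z(w)$ as above.

To see that $Z(w)$ is holomorphic, apply a fixed M\"obius map sending to
$\infty$ the one of $\pm2i$ that lies on the other side. We obtain embeddings
$\tilde\gamma_{w}$ of the unit circle in $\C$. Then $W_{w}$ is the range of the
Cauchy projection of $\tilde\gamma_{w}$. This projection differs from that of
the unit circle by the integral operator with kernel
$$\frac{1}{2\pi i}\left(\frac{\tilde\gamma_{w}'(y)}
{\tilde\gamma_{w}(y)-\tilde\gamma_{w}(x)}-\frac{1}{y-x}\right),$$
which is smooth in $(x,y)$ and holomorphic in $w$. Thus $W_{w}$ is a holomorphic
curve in the Hilbert--Schmidt Grassmannian, and $Z(w)$ is holomorphic.

Put $\Xi(w)=e_{Z(w)}^{\otimes c}$ in the Fock space of $c$ bosons. For real $w$
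it lies in the closed Virasoro submodule $H_{c}$ generated by the vacuum. By
analytic continuation it lies there for all $w$.
\epfv

\begin{prop}[Boosts]\label{boost}
Let $w\in\R$ and $m=\min(s,t,s+w,t-w)\ge s_{0}$. Then
$$\|\varphi\circ\Lambda_{w}-\varphi\|_{\B(O_{s,t})}\le Ce^{-m}.$$
\end{prop}
\pf
By Kaplansky's density theorem it suffices to consider finite sums $X$ of
elementary tensors with $\|X\|\le1$. By (\ref{q3}), the function
$G(w)=\varphi(\Lambda_{w}X)$ is a finite sum of matrix elements of
$e^{-(s+w)L^{L}(0)-(t-w)L^{R}(0)}$. So it is holomorphic for
$-s<\operatorname{Re}w<t$. Since spins are integers, it has period $2\pi i$.

Let $s_{0}-s\le w_{0}\le t-s_{0}$, so that
$\Lambda_{w_{0}}X\in\B(O_{s_{0},s_{0}})$. Put
$\Psi(z)=\Xi(z)\otimes\Xi(-z)\in H$. By (\ref{inner}),
$$G(w_{0}+z)=\frac{\langle\Psi(\bar z),\pi(\Lambda_{w_{0}}X)\Psi(z)\rangle}
{\langle\Psi(\bar z),\Psi(z)\rangle}$$
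for real $z$ with $|z|<4$. By Lemma \ref{hol}, the identity holds on the whole
disc $|z|<4$. Taking $z\in i[-\pi,\pi]$ and using periodicity, we get
$|G|\le C$ on the strip $s_{0}-s\le\operatorname{Re}w\le t-s_{0}$.

Write $G(w)=\sum_{k\in\Z}G_{k}e^{kw}$. For real $w$ in this strip and $k>0$,
Cauchy's estimates give
$$|G_{k}e^{kw}|\le Ce^{-k(t-w-s_{0})},\qquad
|G_{-k}e^{-kw}|\le Ce^{-k(s+w-s_{0})}.$$
If $m\ge s_{0}+1$, then both $G(w)$ and $G(0)$ are within $Ce^{-m}$ of $G_{0}$.
If $m<s_{0}+1$, the assertion is trivial.
\epfv

The next proposition says that absolute continuity of $\varphi$ with respect to
another state can be tested on arbitrarily small intervals.

\begin{prop}[Propagation]\label{propag}
Let $\A_{n}$ be a sequence of nets and let $I_{*},J_{n}\Subset(-1,1)$ be
intervals. Let $\sigma_{n}$ be a state on $\B_{n}(I_{*}\times J_{n})$ which
agrees with the vacuum state on the operators $U^{L}(\gamma)\otimes1$ with
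$\gamma$ supported in $I_{*}$. For an interval $I\Subset I_{*}$, let
$\mathfrak{I}(I)$ be the set of bounded sequences
$Z_{n}\in\B_{n}(I\times J_{n})$ with $\lim_{\U}\sigma_{n}(Z_{n}^{*}Z_{n})=0$.
Then
$$\nu(I)=\sup\big\{\textstyle\lim_{\U}\|\pi_{n}(Z_{n})\Omega_{n}\|\;:\;
(Z_{n})\in\mathfrak{I}(I),\ \|Z_{n}\|\le1\big\}$$
is independent of $I$.
\end{prop}
\pf
Bounded sequences act through the $\pi_{n}$ on the ultraproduct of the spaces
$H_{n}$. Let $\Omega=(\Omega_{n})$ and let $\mathcal{K}(I)$ be the common kernel
of $\mathfrak{I}(I)$. Since $\mathfrak{I}(I)$ is a closed left ideal of a
$C^{*}$-algebra, it has an increasing right approximate unit of positive
contractions. This converges strongly to the projection onto
$\mathcal{K}(I)^{\perp}$. Thus $\nu(I)$ is the distance from $\Omega$ to
$\mathcal{K}(I)$.

Let $f=g^{2}\partial_{u}$ with $g\in C_{c}^{\infty}(I_{*})$ real. By
(\ref{qei}), there is a constant $b$, independent of $n$, such that
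$Q=T^{L}(f)+b\ge0$. Put $V(a)=e^{iaQ}$. We claim that for
$(Z_{n})\in\mathfrak{I}(I)$ and every bounded real sequence $a_{n}$,
\begin{equation}\label{null}
\textstyle\lim_{\U}\sigma_{n}(V(a_{n})^{*}Z_{n}^{*}Z_{n}V(a_{n}))=0.
\end{equation}
Choose an interval $I''\Subset I_{*}$ with closure disjoint from that of $I$,
and let $\epsilon>0$. By the Reeh--Schlieder property of $H_{c}$, there is a
finite linear combination $y$ of operators $U^{L}(\gamma)$, with $\gamma$
supported in $I''$, such that $\lim_{\U}\|(V(a_{n})-y)\Omega_{n}\|<\epsilon$.
By the hypothesis on $\sigma_{n}$, the same estimate holds for the GNS vector of
$\sigma_{n}$. Since $y$ commutes with $Z_{n}$, and is bounded independently of
$n$, (\ref{null}) follows. In particular,
\begin{equation}\label{cov}
V(a)^{*}\mathfrak{I}(I)V(a)=\mathfrak{I}(\exp(-af)I)\qquad\mbox{for }a\in\R.
\end{equation}

Clearly $\nu$ is nondecreasing in $I$. So it suffices to prove
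$\nu(\tilde I)\le\nu(I)$ when $\tilde I\Subset I_{*}$ is obtained from $I$ by
moving one endpoint outward. Suppose that it is the right endpoint. Choose $g$
to vanish at the left endpoint, and to be nonzero on the closed segment between
the two right endpoints. Then $\tilde I=\exp(a_{0}f)I$ for some $a_{0}$, and
$\exp(-af)I\subset I$ for $a\ge0$.

Let $\psi=(\psi_{n})\in\mathcal{K}(I)$ and $Z=(Z_{n})\in\mathfrak{I}(I)$. By
(\ref{null}), the sequence $V(a_{n})^{*}Z_{n}V(a_{n})$ belongs to
$\mathfrak{I}(I)$ for every choice of $a_{n}\in[0,1]$. Hence
$$\lim_{\U}\sup_{0\le a\le1}\|\pi_{n}(Z_{n})V(a)\psi_{n}\|=0.$$
The functions $a\mapsto\pi_{n}(Z_{n})V(a)\psi_{n}$ are holomorphic in the upper
half-plane, continuous up to the boundary and uniformly bounded. By the
two-constants theorem, they tend to $0$ along $\U$ at every point of the open
half-plane. Thus $ZV(a)e^{-\epsilon Q}\psi=0$ for all real $a$ and all
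$\epsilon>0$. By (\ref{cov}), $e^{-\epsilon Q}\psi\in\mathcal{K}(\tilde I)$.
Since
$$\|e^{-\epsilon Q}\psi-\Omega\|\le\|\psi-\Omega\|+\epsilon\|Q\Omega\|,$$
we get $\nu(\tilde I)\le\nu(I)$. For the left endpoint, use $[-1,0]$ in place
of $[0,1]$.
\epfv

Let $\kappa_{r}(u)=(u+a)/(1+au)$, where $a=\tanh(r/2)$. This is the M\"obius
flow preserving $(-1,1)$. Thus $\id\otimes\Ad U^{L}(\kappa_{r})$ is a
one-parameter group of automorphisms of $\B(O)$.

\begin{thm}\label{liouville}
For each $r\in\R$,
$$\lim_{T\to\infty}\ \sup_{\A}\
\big\|\varphi\circ(\id\otimes\Ad U^{L}(\kappa_{r}))-\varphi
\big\|_{\B(O_{T,T})}=0.$$
\end{thm}
\pf
Put $\ell_{0}=e^{-s_{0}}/4$. We first prove that
\begin{equation}\label{transl}
\lim_{T\to\infty}\ \sup_{\A}\ \|\varphi\circ\tau_{u}-\varphi\|_{\B(O_{T,T})}=0
\qquad\mbox{for }0\le u\le\ell_{0}.
\end{equation}
Take nets $\A_{n}$, integers $T_{n}\to\infty$ and contractions
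$X_{n}\in\B_{n}(O_{T_{n},T_{n}})$. By (\ref{lip}), the functions
$u\mapsto\varphi_{n}(\tau_{u}X_{n})$ on $[0,2\ell_{0}]$ are uniformly Lipschitz.
Let $h$ be their limit along $\U$. It suffices to show that $h$ is constant on
$[0,\ell_{0}]$.

Fix $\ell\in(0,\ell_{0}]$ and omit the index $n$. For $0<a\le\ell$ put
$$Y_{a}=\frac1a\int_{0}^{a}\tau_{u}X\,du,\qquad q(a)=\|\pi(Y_{a})\Omega\|^{2}.$$
We have $Y_{2a}=\frac12(Y_{a}+\tau_{a}Y_{a})$. By (\ref{lip}),
$\|\pi(\tau_{a}Y_{a})\Omega\|^{2}\le q(a)+Ca$. The parallelogram law gives
$$\tfrac14\|\pi(Y_{a}-\tau_{a}Y_{a})\Omega\|^{2}\le q(a)-q(2a)+Ca.$$
Sum this over $a=2^{-k}\ell$, $1\le k\le T$. Since $0\le q\le1$, there is
$w\in[0,T\log2]$ such that, for $a=e^{-w}\ell$,
\begin{equation}\label{pigeon}
\|\pi(Y_{a}-\tau_{a}Y_{a})\Omega\|^{2}\le C/T.
\end{equation}
Now boost this operator back to the scale $\ell$:
$$Z=\Lambda_{-w}(Y_{a}-\tau_{a}Y_{a})
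=\frac1\ell\int_{0}^{\ell}(\tau_{u}-\tau_{u+\ell})\Lambda_{-w}X\,du.$$
Since $T-w\to\infty$, for large $n$ it belongs to $\B(I\times J_{n})$, where
$I=(-\ell,3\ell)$ and $J_{n}=(-e^{-T-w},e^{-T-w})$.

Apply Proposition \ref{propag} with $I_{*}=(-e^{-s_{0}},e^{-s_{0}})$ and
$\sigma_{n}=\varphi\circ\Lambda_{w}$. Its hypothesis holds because the vacuum is
boost invariant. By Proposition \ref{boost},
$$\nu\big((-e^{-s},e^{-s})\big)^{2}\le Ce^{-s}\qquad\mbox{for every }s>s_{0}.$$
Hence $\nu=0$. By (\ref{pigeon}), $(Z_{n})\in\mathfrak{I}(I)$, and therefore
$\lim_{\U}\varphi_{n}(Z_{n})=0$.

For $0\le u\le2\ell$, the double cone $D_{u}=(u,0)+\frac12D$ is contained in
$D$, so that $M'\subset\A(D_{u})'$. A translation and a dilation carry $D_{u}$
to $D$. Proposition \ref{boost} therefore gives
$$|\varphi(\tau_{u}\Lambda_{-w}X)-\varphi(\tau_{u}X)|\le Ce^{w-T}$$
for large $n$. We conclude that $\int_{0}^{\ell}h=\int_{\ell}^{2\ell}h$ for
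every $\ell\le\ell_{0}$. So the mean of $h$ over $[0,\ell]$ is unchanged when
$\ell$ is halved, and it must equal $h(0)$. Thus $h$ is constant on
$[0,\ell_{0}]$, and (\ref{transl}) is proved.

Let $\epsilon(r)$ be the upper limit, as $T\to\infty$, of the supremum in the
theorem. Since $U^{L}(\kappa_{r})$ fixes $\Omega$,
$$\varphi\circ(\id\otimes\Ad U^{L}(\kappa_{-r}))
=\varphi\circ\alpha_{(\kappa_{r},\id)}.$$
The map $\kappa_{r}$ is obtained by applying, in this order,
$$u\mapsto u/(1+au),\qquad u\mapsto(1-a^{2})u,\qquad u\mapsto u+a.$$
Let $r>0$ be small. On $O_{T,T}$, the first map is generated by
$u^{2}\partial_{u}$ cut off at the scale $e^{-T}$. This cut-off field is
$e^{-T}$ times the push-forward of a fixed field by a dilation. By (\ref{lip}),
the first map therefore changes $\varphi$ by at most $Ce^{-T}$. The second
changes it by at most $Cr^{2}$, again by (\ref{lip}). The third is covered by
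(\ref{transl}). Hence $\epsilon(-r)\le Cr^{2}$. The function $\epsilon$ is even
and subadditive, because it comes from a group of automorphisms. So it vanishes
identically.
\epfv

We turn to the energy estimate. The algebra $\B(O)$ is in standard form on
$H\otimes H$, with cyclic and separating vector $\Omega\otimes\Omega$. Recall
that every normal positive functional $\sigma$ is given by a unique vector
$\sigma^{1/2}$ of the natural cone, and that
\begin{equation}\label{ps}
\|\sigma_{1}^{1/2}-\sigma_{2}^{1/2}\|^{2}\le\|\sigma_{1}-\sigma_{2}\|
\end{equation}
(see \cite{T}, Chapter IX). For $\psi\in H\otimes H$, let $|\psi|$ be the vector
of the natural cone which gives the same functional on $\B(O)$ as $\psi$. Let
$P$ be one of the four operators $P^{L}_{\pm}$, $P^{R}_{\pm}$, and let
$\mathcal{E}$ be the closed quadratic form of $1\otimes P$, extended by
$+\infty$. The next lemma is the usual contraction property of a
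noncommutative Dirichlet form \cite{Ci}.

\begin{lemma}\label{dirichlet}
For every $\psi\in H\otimes H$, we have $\mathcal{E}(|\psi|)\le2\mathcal{E}(\psi)$.
\end{lemma}
\pf
Put $S=1\otimes e^{-rP}$ with $r>0$. Formula (\ref{q1}) holds, with the same
proof and the opposite sign of the flow, for the algebra
$\operatorname{Mat}_{2}(\C)\otimes\A(O)\vt M'$. Thus $1\otimes S$ preserves the
natural cone of this algebra. In particular, $S$ commutes with the modular
conjugation $\JJ_{\B}$ of $\B(O)$. The vector
$$\Psi=\begin{pmatrix}0&\psi\\ \JJ_{\B}\psi&0\end{pmatrix}$$
has a Jordan decomposition $\Psi_{+}-\Psi_{-}$. By polar decomposition,
$\Psi_{+}+\Psi_{-}$ is diagonal, with entries $|\psi|$ and $|\JJ_{\B}\psi|$. It
has the same norm as $\Psi$. Since
$\langle\Psi_{+},(1\otimes S)\Psi_{-}\rangle\ge0$, the expectation of
$1\otimes(1-S)$ in $\Psi_{+}+\Psi_{-}$ is at most that in $\Psi$. Hence
$$\langle|\psi|,(1-S)|\psi|\rangle\le2\langle\psi,(1-S)\psi\rangle.$$
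Divide by $r$ and let $r\to0$.
\epfv

\begin{prop}[Energy]\label{energy}
Let $O\Subset\frac12D$, and let $\xi=\varphi^{1/2}$ for the algebra $\B(O)$.
Then $\mathcal{E}(\xi)\le C$.
\end{prop}
\pf
The four cases are alike, so take $P=P^{L}_{+}$. In the coordinate
$x=2(1+u)/(1-u)$ we have $P=T^{L}(\partial_{x})$. The intervals $(-1,1)$ and
$(-\frac12,\frac12)$ become $(0,\infty)$ and $(\frac23,6)$. Fix a smooth function
$g$ with $0\le g\le1$ which vanishes near $[\frac23,6]$ and equals $1$ outside a
compact subset of $(0,\infty)$. Put $R=1\otimes T^{L}(g^{2}\partial_{x})$. We
claim that for $\psi$ in the domain of $R$,
\begin{equation}\label{ant}
\mathcal{E}(|\psi|)\le2\langle\psi,R\psi\rangle+\frac{c}{6\pi}\int g'(x)^{2}dx.
\end{equation}

Choose a nonzero function $b\ge0$ in $C_{c}^{\infty}(1,2)$, and put
$$g_{k}(x)=g(x)+\frac{1-g(x)}{k}+\epsilon_{k}b(x/\lambda_{k}).$$
If $\lambda_{k}\ge k$ is large enough, we can choose $\epsilon_{k}\in[0,1/k]$
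so that $\int(g_{k}^{-2}-1)dx=0$. Then there is a diffeomorphism $\gamma_{k}$,
compactly supported in $(0,\infty)$, with $1/\gamma_{k}'=g_{k}^{2}$. Since
$U^{L}(\gamma_{k})\in M$, the unitary $1\otimes U^{L}(\gamma_{k})$ commutes with
$\B(O)$. So applying it to $\psi$ does not change $|\psi|$. For $\psi$ in the
algebraic tensor product of $H$ and $H^{\infty}$, Lemma \ref{dirichlet} and
(\ref{schwarz}) give
$$\mathcal{E}(|\psi|)\le
2\langle\psi,(1\otimes T^{L}(g_{k}^{2}\partial_{x}))\psi\rangle
+\frac{c}{6\pi}\int g_{k}'(x)^{2}dx.$$
The energy density of such a $\psi$ is a smooth quadratic differential on the
circle, and so it is an integrable function of $x$. Moreover, $g_{k}\to g$
uniformly and $\int g_{k}'^{2}\to\int g'^{2}$. This proves (\ref{ant}) on a core
for $R$. The general case follows, since $\psi\mapsto|\psi|$ is continuous and
$\mathcal{E}$ is lower semicontinuous.

By the split property, $a\otimes a'\mapsto\omega(aa')$ is normal on the larger
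algebra $\A(O)\vt\A(\frac12D)'$. Let $\psi\in H\otimes H$ represent it there.
Then $|\psi|=\xi$. The operator $T^{L}(g^{2}\partial_{x})$ is affiliated with
$\A(\frac12D)'$. So the spectral measure of $R$ in $\psi$ is that of
$T^{L}(g^{2}\partial_{x})$ in $\Omega$. It follows that $\psi$ is in the domain
of $R$ and that $\langle\psi,R\psi\rangle=0$. Now apply (\ref{ant}).
\epfv

\section{A compactness theorem for theories with a spectral gap}

We now fix $c<\infty$ and $\delta>0$.

\begin{thm}\label{mixing}
We have
$$\lim_{T\to\infty}\ \sup_{\A\in\MM(c,\delta)}
\|\varphi-\omega\otimes\omega\|_{\B(O_{T,T})}=0.$$
\end{thm}
\pf
Choose an integer $c_{1}\ge c+1$. Tensor $\A$ with the two-dimensional Virasoro
net of central charges $c_{1}-c^{L}$ and $c_{1}-c^{R}$. The product is split, has
both central charges equal to $c_{1}$, and has gap at least $\min(\delta,2)$. The
assertion for the product implies the assertion for $\A$ by restriction. So we
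may use the results of Section 2.

Take nets $\A_{n}$ and $T_{n}\to\infty$. Let $\xi_{n}=\varphi_{n}^{1/2}$ for the
algebra $\B_{n}(O_{T_{n},T_{n}})$. In this proof, all operators act on the second
factor of $H_{n}\otimes H_{n}$. The unitary $U^{L}(\kappa_{r})$ normalizes the
algebra and fixes $\Omega_{n}\otimes\Omega_{n}$, so it preserves the natural
cone. By Theorem \ref{liouville} and (\ref{ps}),
$$\|U^{L}(\kappa_{r})\xi_{n}-\xi_{n}\|\to0\qquad\mbox{for each }r.$$
Conjugation by $U^{L}(\kappa_{r})$ multiplies $P^{L}_{+}$ and $P^{L}_{-}$ by the
reciprocal factors $e^{r}$ and $e^{-r}$. Let $P$ be either of these operators. For
the appropriate sign of $r$, Proposition \ref{energy} and the inequality
$|e^{iy}-1|^{2}\le2|y|$ give
$$\sup_{|a|\le1}\|(e^{iaP}-1)\xi_{n}\|\le
2\|U^{L}(\kappa_{r})\xi_{n}-\xi_{n}\|+Ce^{-|r|/2}.$$
So the left-hand side tends to $0$. The same holds for $P^{R}_{\pm}$.

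These four one-parameter groups generate the product of the two M\"obius groups.
Every element of a given compact subset is therefore a product of a bounded number
of factors $e^{iaP}$ with $|a|\le1$. In particular,
$\sup_{|a|\le1}\|(e^{ia\dd}-1)\xi_{n}\|\to0$. Averaging the square over $a$ gives
$$\Big\langle\xi_{n},\Big(1-\frac{\sin\dd}{\dd}\Big)\xi_{n}\Big\rangle\to0.$$
By the gap, there are unit vectors $\zeta_{n}$ with
$\|\xi_{n}-\zeta_{n}\otimes\Omega_{n}\|\to0$. So $\varphi_{n}$ is asymptotic in norm
to the product of the state of $\zeta_{n}$ and $\omega$. Restriction to the first
factor shows that the state of $\zeta_{n}$ is asymptotic to $\omega$.
\epfv

\begin{cor}\label{ac}
Let $\A_{n}\in\MM(c,\delta)$ and $O\Subset D$, and let $Z_{n}\in\B_{n}(O)$ be a
bounded sequence. If $\|Z_{n}(\Omega_{n}\otimes\Omega_{n})\|\to0$, then
$\|\pi_{n}(Z_{n})\Omega_{n}\|\to0$.
\end{cor}
\pf
Make the same reduction of the central charges. Apply Proposition \ref{propag} with
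$\sigma_{n}=\omega\otimes\omega$, first on the left and then on the right. It shows
that the quantity $\nu$ is the same for $O$ as for any $O_{T,T}$ with $T>0$. By
Theorem \ref{mixing}, it is $0$. This gives convergence along $\U$. Since it applies
to every subsequence, it gives convergence.
\epfv

Identify $H\otimes H$ with the Hilbert--Schmidt operators by
$\psi\otimes\JJ\psi'\mapsto|\psi\rangle\langle\psi'|$. From now on $\|\cdot\|_{2}$
denotes the Hilbert--Schmidt norm. For $X\in M\vt M'$, put
$$j(X)=(\Delta\otimes\Delta^{-1})^{1/4}X(\Omega\otimes\Omega).$$
Thus $j(a\otimes\bar b)=|j(a)\rangle\langle j(b)|$ and $\|j(X)\|_{2}\le\|X\|$. For a
bounded operator $S$ on $H$, define
$$\|S\|_{L^{1}}=\sup|\Tr(Sj(X))|,$$
where $X$ runs over the contractions in the algebraic tensor product of $M$ and $M'$.
For a commutative algebra, this would be the $L^{1}$-norm of the integral kernel of
$S$. We have $\|S\|_{L^{1}}\le\|S\|_{2}$. Note that $\|e^{-s\dd}\|_{2}^{2}$ is the
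partition function $\Tr e^{-2s\dd}$.

\begin{thm}\label{rank}
For $s,\eta>0$, there is $K=K(c,\delta,s,\eta)$ with the following property. For every
$\A\in\MM(c,\delta)$ there is an operator $S$, of rank and norm at most $K$, such that
$$\|e^{-s\dd}-S\|_{L^{1}}\le\eta.$$
\end{thm}
\pf
Let $\varphi_{s}=\varphi\circ(\beta_{s,s}\otimes\id)$. It is a normal state on
$M\vt M'$. By (\ref{q3}), $\varphi_{s}(X)=\Tr(e^{-s\dd}j(X))$ for algebraic $X$. We
consider a sequence of nets in $\MM(c,\delta)$ and of algebraic contractions $X$, and
omit the index $n$.

First we show that
\begin{equation}\label{hs}
\|j(X)\|_{2}\to0\quad\mbox{implies}\quad\varphi_{s}(X)\to0.
\end{equation}
Let $\theta_{r}=\Ad(\Delta^{ir}\otimes\Delta^{-ir})$. By the invariance of the vacuum,
$\varphi_{s}\circ\theta_{r}$ is obtained from $\varphi_{s}$ by moving $O_{s,s}$ inside
$D$ by a M\"obius transformation depending smoothly on $r$. So (\ref{lip}) gives
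$\|\varphi_{s}\circ\theta_{r}-\varphi_{s}\|\le C(c,s)|r|$. Let $X^{\epsilon}$ be the
average of $\theta_{r}(X)$ with respect to a centered Gaussian of variance
$\epsilon^{2}$. Then $|\varphi_{s}(X^{\epsilon}-X)|\le C(c,s)\epsilon$. By the spectral
theorem, $\|X^{\epsilon}(\Omega\otimes\Omega)\|\le C(\epsilon)\|j(X)\|_{2}$. Corollary
\ref{ac} gives $\varphi_{s}(X^{\epsilon})\to0$, and (\ref{hs}) follows.

Next we replace the Hilbert--Schmidt norm by the operator norm:
\begin{equation}\label{op}
\|j(X)\|\to0\quad\mbox{implies}\quad\varphi_{2s}(X)\to0.
\end{equation}
Write $X=\sum_{i}a_{i}\otimes\bar b_{i}$ and $x=j(X)$, and put
$$W=\sum_{i,k}\varphi_{s}(b_{k}\otimes\bar b_{i})\,a_{i}\otimes\bar a_{k}.$$
This is obtained from the tensor product of $X$ and its conjugate by applying a state to
two of the four factors. So $\|W\|\le1$. We have $j(W)=xe^{-s\dd}x^{*}$, and hence
$\|j(W)\|_{2}\le\|x\|\to0$. By (\ref{hs}),
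$$\|e^{-s\dd/2}xe^{-s\dd/2}\|_{2}^{2}=\varphi_{s}(W)\to0.$$
Let $X'$ be the contraction obtained from $X$ by applying $\beta_{s/2,s/2}$ to all the
$a_{i}$ and $b_{i}$. By (\ref{q2}), $j(X')=e^{-s\dd/2}xe^{-s\dd/2}$. Using (\ref{hs})
again, we get $\varphi_{2s}(X)=\varphi_{s}(X')\to0$.

Since $s$ and the sequence were arbitrary, (\ref{op}) gives a constant
$K_{0}=K_{0}(c,\delta,s,\eta)$ such that
$$|\varphi_{s}(X)|\le\tfrac{\eta}{2}\|X\|+K_{0}\|j(X)\|$$
for every net in $\MM(c,\delta)$ and every algebraic $X$. By the Hahn--Banach theorem,
there is an operator $S_{0}$ of trace norm at most $K_{0}$ with
$\|e^{-s\dd}-S_{0}\|_{L^{1}}\le\eta/2$. Discard the singular values of $S_{0}$ which are
smaller than $\eta^{2}/(4K_{0})$. The discarded part has Hilbert--Schmidt norm at most
$\eta/2$. The remaining part $S$ has rank at most $4K_{0}^{2}/\eta^{2}$.
\epfv

The following consequence is the compactness condition of Haag and Swieca \cite{HSw},
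with bounds that are uniform in the theory.

\begin{cor}\label{cover}
For every double cone $O$ and every $\eta>0$, there is $N=N(c,\delta,O,\eta)$ such that,
for all $\A\in\MM(c,\delta)$, the set
$$\{e^{-\dd}a\Omega\;:\;a\in\A(O),\ \|a\|\le1\}$$
is covered by $N$ balls of radius $\eta$.
\end{cor}
\pf
Apply Theorem \ref{rank} to $X=a\otimes\bar a$ with $a\in M$. We obtain
$$\|j(\beta_{s/2,s/2}(a))\|^{2}\le\eta\|a\|^{2}+\|a\|\,\|Sj(a)\|.$$
For $\|a\|\le1$, the vectors $Sj(a)$ lie in a ball of radius $K$ in a space of dimension
at most $K$. Using the inequality for differences, we see that the image under $j$ of the
unit ball of $\A(O_{s/2,s/2})$ is totally bounded, uniformly in $\A$.

Choose $\tilde O\Supset O$, with modular operator $\tilde\Delta$. By M\"obius covariance,
the same holds for the vectors $\tilde\Delta^{1/4}a\Omega$, with $a$ in the unit ball of
$\A(O)$. Since $\log\tilde\Delta$ is a M\"obius generator, (\ref{sobolev}) gives
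$\|(\log\tilde\Delta)e^{-\dd}\|\le C(c,O)$. Splitting the spectrum of $\log\tilde\Delta$
at $-\lambda$, we get
$$\|e^{-\dd}a\Omega\|\le e^{\lambda/4}\|\tilde\Delta^{1/4}a\Omega\|+C(c,O)\|a\|/\lambda$$
for all $\lambda>0$. The assertion follows.
\epfv

Given isometries $W_{n}:H\to H_{n}$ and uniformly bounded operators $x_{n}$ on $H_{n}$, we
write $x_{n}\to x$ if both $x_{n}W_{n}-W_{n}x$ and $x_{n}^{*}W_{n}-W_{n}x^{*}$ tend strongly
to $0$. The next definition is a strengthened form of Effros--Mar\'echal convergence of von
Neumann algebras \cite{HW}.

\begin{defn}\label{conv}
{\rm A sequence of conformal nets $\A_{n}$ {\it converges} to $\A$ if there are isometries
$W_{n}:H\to H_{n}$ with $W_{n}\Omega=\Omega_{n}$ such that, for every double cone $O$:
\begin{enumerate}
\item $e^{iT_{n}^{L}(f)}\to e^{iT^{L}(f)}$ and $e^{iT_{n}^{R}(f)}\to e^{iT^{R}(f)}$ for every
$f$.
\item For every $a\in\A(O)$, there are $a_{n}\in\A_{n}(O)$ with $\|a_{n}\|\le\|a\|$ and
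$a_{n}\to a$.
\item Let $a_{n}\in\A_{n}(O)$ be a bounded sequence defined for infinitely many $n$. Then along
a subsequence, $W_{n}^{*}a_{n}W_{n}$ converges weakly to some $a\in\A(O)$, and
$$\|e^{-\dd_{n}}a_{n}\Omega_{n}-W_{n}e^{-\dd}a\Omega\|\to0.$$
\end{enumerate}}
\end{defn}

The first two conditions give convergence of all vacuum correlation functions of bounded local
observables. The third says that no local degree of freedom of finite energy is lost in the
limit.

\begin{thm}\label{main}
Every sequence in $\MM(c,\delta)$ has a subsequence converging to a net in $\MM(c,\delta)$,
which acts on a separable Hilbert space. If the nets in the sequence are complete, so is the
limit.
\end{thm}
\pf
We first construct the limit. In the ultraproduct of the $H_{n}$, let $H_{0}$ be the closure
of the space of vectors having representatives with uniformly bounded spectral support for the
$\dd_{n}$. Let $P_{0}$ be the projection onto $H_{0}$. By (\ref{sobolev}), the Virasoro operators
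pass to the limit on $H_{0}$. For the same reason, the ultraproducts of the unitaries
$U_{n}(\gamma)$ preserve $H_{0}$ and integrate these operators. On $H_{0}$, the central charges
are at most $c$, spins are integers, and $\dd\ge\delta$ on the orthogonal complement of
$\Omega=(\Omega_{n})$.

Let $\A^{\circ}(O)$ be the $C^{*}$-algebra of bounded sequences $a_{n}\in\A_{n}(O)$ whose
ultraproduct commutes with $P_{0}$. Let $H\subset H_{0}$ be the closed subspace generated from
$\Omega$ by all these algebras. Let $\A(O)$ be the weak closure of $\A^{\circ}(O)$ on $H$. Every
diffeomorphism is a product of diffeomorphisms supported in intervals, so $H$ is invariant under
all $U(\gamma)$. The four axioms in Definition \ref{net} are inherited from the $\A_{n}$.

Let $a=(a_{n})$ be any bounded sequence with $a_{n}\in\A_{n}(O)$. We claim that $P_{0}aP_{0}$ and
its adjoint preserve $H$, and that the restriction $a^{\infty}$ of $P_{0}aP_{0}$ to $H$ lies in
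$\A(O)$. The M\"obius transformations $g$ with $gO\Subset O$ form an open set with the identity in
its closure. Average $U_{n}(g)a_{n}U_{n}(g)^{*}$ against a smooth probability density with compact
support in this set. The result has uniformly bounded commutator with $\dd_{n}$, and so belongs to
$\A^{\circ}(O)$. As the support shrinks to the identity, these averages converge weakly on $H_{0}$
to $P_{0}aP_{0}$. This proves the claim. The ultraproduct of the $e^{-\dd_{n}}$ vanishes on
$H_{0}^{\perp}$, so we also have
\begin{equation}\label{noloss}
(e^{-\dd_{n}}a_{n}\Omega_{n})_{\U}=e^{-\dd}a^{\infty}\Omega.
\end{equation}

By Corollary \ref{cover}, the vectors (\ref{noloss}) with $\|a_{n}\|\le1$ form a totally bounded
set. By the Reeh--Schlieder property, they span a dense subspace of $H$. Thus $H$ is separable.

We now extract the subsequence. We may assume that all $H_{n}$ are infinite-dimensional, since
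$H_{n}$ is either infinite-dimensional or equal to $\C\Omega_{n}$. Lift an orthonormal basis of $H$
beginning with $\Omega$, and orthonormalize longer and longer initial segments of the lifts. This
gives isometries $W_{n}:H\to H_{n}$ with $W_{n}\Omega=\Omega_{n}$ and $(W_{n}\psi)_{\U}=\psi$ for all
$\psi\in H$. Condition 1 of Definition \ref{conv} holds along $\U$. By Kaplansky's theorem, so does
Condition 2 for a countable $*$-strongly dense subset of the unit ball of $\A(O)$. Let $\rho$ be a
metric for the weak operator topology on the contractions of $H$. By the claim and (\ref{noloss}),
$$\lim_{\U}\ \sup_{a_{n}}\ \inf_{a}\Big(\rho(W_{n}^{*}a_{n}W_{n},a)
+\|e^{-\dd_{n}}a_{n}\Omega_{n}-W_{n}e^{-\dd}a\Omega\|\Big)=0,$$
where $a_{n}$ and $a$ run over the unit balls of $\A_{n}(O)$ and $\A(O)$. Restrict to a countable
dense set of vector fields and to double cones with rational endpoints. Then only countably many
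limits are involved, and they all hold along one subsequence. The remaining cases follow by
approximation, using (\ref{sobolev}) and the inner and outer continuity of $\A(O)$.

Next we prove the split property. Let $X_{n}\in M_{n}\vt M_{n}'$ be a bounded sequence, and let
$X^{\infty}$ be the compression of its ultraproduct to $H\otimes H$. Applying a vector functional to
one tensor factor of $X_{n}$ gives a bounded sequence in $\A_{n}(D)$ or $\A_{n}(D')$. The claim above
has two consequences. First, $X^{\infty}\in M\vt M'$. Second, the projection of
$(X_{n}(\Omega_{n}\otimes\Omega_{n}))_{\U}$ to $H_{0}\otimes H_{0}$ is
$X^{\infty}(\Omega\otimes\Omega)$.

Take $S_{n}$ from Theorem \ref{rank}. By (\ref{q2}),
$$\|e^{-3s\dd_{n}}-e^{-s\dd_{n}}S_{n}e^{-s\dd_{n}}\|_{L^{1}}\le\eta.$$
The $S_{n}$ have bounded rank and norm, and $\JJ_{n}$ commutes with $\dd_{n}$. So the operators
$e^{-s\dd_{n}}S_{n}^{*}e^{-s\dd_{n}}$ define a vector of $H_{0}\otimes H_{0}$. The modular groups are
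M\"obius subgroups and are strongly continuous on $H_{0}$. We can therefore approximate this vector
within $\eta$ by its average over the modular group against a function with compactly supported
Fourier transform. The factor $(\Delta\otimes\Delta^{-1})^{1/4}$ in $j(X_{n})$ can then be moved onto
the approximating vector. We obtain $\zeta\in H\otimes H$, independent of $(X_{n})$, such that
$$\big|\textstyle\lim_{\U}\varphi_{3s,n}(X_{n})
-\langle\zeta,X^{\infty}(\Omega\otimes\Omega)\rangle\big|\le2\eta\sup_{n}\|X_{n}\|.$$
The compressions of sequences of contractions are weakly dense in the unit ball of $M\vt M'$. Hence,
as $\eta\to0$, these vector functionals converge in norm to a normal functional on $M\vt M'$. On
elementary tensors from $\A^{\circ}(D)$ and $\A^{\circ}(D')$, and thus on all elementary tensors, this
functional is $a\otimes b\mapsto\omega(\beta_{3s,3s}(a)b)$. Since $s$ is arbitrary, $\A$ is split.

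Let $O_{1}\Subset O_{3}'$. We use $\pi$ also for the multiplication map on $\A(O_{1})\vt\A(O_{3})$. By
M\"obius covariance, the argument just given shows that
\begin{equation}\label{two}
\textstyle\lim_{\U}\omega_{n}(\pi_{n}(X_{n}))=\omega(\pi(X^{\infty}))
\end{equation}
for every bounded sequence $X_{n}\in\A_{n}(O_{1})\vt\A_{n}(O_{3})$. Multiply $X_{n}$ on both sides by
elements of $\A^{\circ}(O_{1})\otimes1$ and use the Reeh--Schlieder property. Then (\ref{two}) shows
that the compression to $H$ of any bounded sequence in $R_{n}=\A_{n}(O_{1})\vee\A_{n}(O_{3})$ lies in
$R=\A(O_{1})\vee\A(O_{3})$.

Finally, suppose that the $\A_{n}$ are complete. We argue as in the commutant theorem of \cite{HW}. Let
$y\in R'$ be unitary, and let $(\psi_{n})$ represent $y\Omega$. The vectors $y\Omega$ and $\Omega$ give
the same state on $R$. By the preceding paragraph, the norm distance between the functionals of
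$\psi_{n}$ and $\Omega_{n}$ on $R_{n}$ tends to $0$ along $\U$. The vector $\Omega_{n}$ is cyclic and
separating for $R_{n}$. By (\ref{ps}) and polar decomposition, there are partial isometries
$y_{n}\in R_{n}'$ with $\lim_{\U}\|y_{n}\Omega_{n}-\psi_{n}\|=0$. Since
$R_{n}'=\A_{n}(O_{2})\vee\A_{n}(O_{4})$, their compression $y^{\infty}$ lies in
$\A(O_{2})\vee\A(O_{4})\subset R'$. Now $y^{\infty}\Omega=y\Omega$ and $\Omega$ is separating for $R'$.
So $y=y^{\infty}$, and $\A$ is complete.
\epfv

We end with the application to full field algebras. Let $F$ be a conformal full field algebra in the
sense of \cite{HK}, with full vertex operator map $\mathbb{Y}$, and suppose that it is unitary in the
sense of \cite{AMT}. Let $H$ be its Hilbert space completion. For $w\in F$ and a test function $\chi$ on
the cylinder, put
$$\mathbb{Y}(w,\chi)=\int\chi(\theta,\theta')\,e^{i\theta L^{L}(0)+i\theta'L^{R}(0)}\,
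\mathbb{Y}(w;1,1)\,e^{-i\theta L^{L}(0)-i\theta'L^{R}(0)}\,d\theta\,d\theta'.$$
A homogeneous quasi-primary vector $w$ is {\it Hermitian} if $\mathbb{Y}(w,\chi)$ is symmetric for all
real $\chi$. The following is the analogue of strong locality in \cite{CKLW}.

\begin{defn}
{\rm We call $F$ {\it strongly local} if the operators $\mathbb{Y}(w,\chi)$ act on $H^{\infty}$ and there
is a conformal net on $H$, with the same Virasoro operators, having the following property. For
Hermitian $w$ and real $\chi$ supported in $O$, the operator $\mathbb{Y}(w,\chi)$ has a self-adjoint
extension affiliated with $\A(O)$.}
\end{defn}

\begin{cor}\label{fields}
Let $E\ge1$ and $B>0$. Let $\chi\ge0$ be a test function of integral $1$ supported in
$O=\{|\theta|,|\theta'|<1/E\}$. There is $N=N(c,\delta,E,B)$ with the following property. Let $F$ be a
strongly local unitary conformal full field algebra whose net lies in $\MM(c,\delta)$. Then every
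orthonormal family of Hermitian quasi-primary vectors $w$ of total weight at most $E$ which satisfy
$$\langle\Omega,\mathbb{Y}(w,\chi)^{4}\Omega\rangle\le B^{2}$$
has at most $N$ members.
\end{cor}
\pf
By the creation property, $\mathbb{Y}(w,\chi)\Omega$ lies in the M\"obius submodule generated by $w$. If
$w$ has weights $(h^{L},h^{R})$, the component of this vector along $w$ is
$$\int\chi(\theta,\theta')e^{i\theta h^{L}+i\theta'h^{R}}d\theta\,d\theta',$$
which has real part at least $\cos1>1/2$. Orthogonal quasi-primary vectors generate orthogonal
submodules. So the vectors $e^{-\dd}\mathbb{Y}(w,\chi)\Omega$ are pairwise orthogonal and have norm at
least $e^{-E}/2$.

Let $a_{w}\in\A(O)$ be the spectral truncation to $[-\lambda,\lambda]$ of the self-adjoint extension of
$\mathbb{Y}(w,\chi)$, where $\lambda=8Be^{E}$. By Chebyshev's inequality,
$$\|\mathbb{Y}(w,\chi)\Omega-a_{w}\Omega\|\le B/\lambda=e^{-E}/8.$$
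Thus $\|a_{w}\|\le\lambda$, and the vectors $e^{-\dd}a_{w}\Omega$ are at mutual distance at least
$e^{-E}/4$. Corollary \ref{cover} bounds their number.
\epfv

\begin{rema}
{\rm Neither the bound on the central charge nor the gap can be omitted. Tensor powers of a nontrivial
net have a fixed gap and violate the conclusion of Corollary \ref{cover}. Free bosons on circles of
growing radius have $c=1$ and violate the conclusion of Corollary \ref{fields}, because of their momentum
fields.}
\end{rema}

\end{document}
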